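# Toric uniformization of Λ-schemes and the Λ-form of Hilbert's twelfth problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every normal integral scheme of finite type over $\mathbb Z$ with commuting Frobenius lifts is the quotient of an open subscheme of a toric scheme by a finite group. This is the toric uniformization theorem that Borger proposed in 2009 for varieties over the field with one element. Over a number field $K$, we determine which abelian extensions can be obtained from periodic points of schemes with commuting Frobenius lifts. The maximal abelian extension can be obtained only when $K$ is $\mathbb Q$ or imaginary quadratic. This answers a question of Borger and de Smit.

## 1. Introduction

The abelian part $\mathbb Z[\mathbb Q/\mathbb Z]$ of the integral Bost–Connes system is assembled from the subschemes $\mu_n\subset\mathbb G_m$. Connes and Consani [CC] identify its endomorphisms with the Frobenius operators on Witt vectors. The underlying structure is a commuting family of Frobenius lifts on $\mathbb G_m$, which is Borger's notion of descent to $\mathbb F_1$ [Bo].

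Two questions arise. Which other varieties carry this structure? Can some variety produce the class field theory of a number field, as $\mathbb G_m$ does for $\mathbb Q$? We answer both.

Let $K$ be a number field with ring of integers $O$, and let $P$ be a set containing almost all primes of $O$. A **$\Lambda_P$-scheme** is a separated flat $O$-scheme $X$ of finite type with commuting $O$-endomorphisms $\psi_\mathfrak q$, $\mathfrak q\in P$, such that $\psi_\mathfrak q$ induces the $N\mathfrak q$-power Frobenius on the fibre at $\mathfrak q$. Fibres may be empty. We define $\psi_\mathfrak a$ multiplicatively. When $P$ contains all primes we speak of a **$\Lambda$-scheme**. The affine $\Lambda$-schemes over $\mathbb Z$ are the spectra of the finitely generated torsion-free $\lambda$-rings [Wi].

### The classification over $\mathbb Z$

Let $M$ be a lattice, written multiplicatively. For $n$ prime to $m$, let $[n]$ be the endomorphism of $\mathbb Z[\zeta_m][M]$ that raises every element of $\mu_m\times M$ to its $n$-th power. It acts on the toric $\mathbb Z[\zeta_m]$-scheme $Y_\Delta$ of any fan $\Delta$.

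**Theorem A.** *Let $X$ be a normal integral $\Lambda$-scheme over $\mathbb Z$. There exist $m$, $M$, $\Delta$, an open subscheme $Y\subset Y_\Delta$ containing the generic fibre, and a finite group $\Gamma\subset\operatorname{Aut}(\mu_m\times M)$ preserving $Y$, such that*
$$X\cong Y/\Gamma .$$
*For every prime $p$ with $X_{\mathbb F_p}\ne\emptyset$, we have $p\nmid m$, and $\psi_p$ is induced by $[p]$. In particular, if $X\to\operatorname{Spec}\mathbb Z$ is surjective, then $m=1$ and $\Gamma\subset GL(M)$.*

For an arbitrary $\Lambda$-scheme over $\mathbb Z$, the theorem applies to the normalization of each irreducible component after finitely many primes are inverted (§6).

**Corollary.** *The finitely generated $\lambda$-rings that are normal domains, and in which no prime number is invertible, are exactly the rings $\mathbb Z[S]^\Gamma$ with $\psi_p(s)=s^p$. Here $S$ is the monoid of lattice points of a rational polyhedral cone, and $\Gamma$ is a finite group of automorphisms of $S$.*

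### Class field theory

Following [BS2], call two ideals $\mathfrak a,\mathfrak b$ equivalent modulo a cycle $\mathfrak f$ if they have the same gcd $\mathfrak d$ with $\mathfrak f$, and $\mathfrak a/\mathfrak d$ and $\mathfrak b/\mathfrak d$ have the same ray class modulo $\mathfrak f/\mathfrak d$. A point $y\in X(\bar K)$ is **$\Lambda$-periodic** if, for some $\mathfrak f$, the point $\psi_\mathfrak a y$ depends only on the class of $\mathfrak a$. These points generate an abelian extension $K(X)$ of $K$.

Let $H$ be the identity component of the Zariski closure of $O^\times$ in $\operatorname{Res}_{K/\mathbb Q}\mathbb G_m$. Put $H(\hat{\mathbb Z})=H(\mathbb A_f)\cap\hat O^\times$. Let $K^H\subset K^{\rm ab}$ be the field fixed by its image under the reciprocity map $\operatorname{rec}$.

**Theorem B.**

1. *For every $\Lambda_P$-scheme $X$, the extension $K(X)K^H/K^H$ is finite.*
2. *Conversely, if $L/K$ is abelian and $LK^H/K^H$ is finite, then $L\subset K(X)$ for some $\Lambda$-scheme $X$.*
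3. *If $K$ is neither $\mathbb Q$ nor imaginary quadratic, then $\operatorname{Gal}(K^{\rm ab}/K(X))$ is never topologically finitely generated. In particular $K(X)\ne K^{\rm ab}$.*

Part (2) is classical complex multiplication. The new content is (1) and (3): up to finite extensions, Frobenius lifts produce nothing beyond roots of unity and torsion of CM abelian varieties. Part (3) answers question (Q4) of [BS2] negatively. For the same fields, and $P$ as above, it also answers (Q1)–(Q3) negatively.

### Previous results

The classification over $\mathbb Z$ was known in relative dimension zero [BS1] and for the affine line [Cl]. Borger [Bo] proved that smooth proper $\Lambda$-schemes have abelian Artin–Tate cohomology, and that $\Lambda$-schemes of finite type have cyclotomic points. He proposed there that all examples come from toric varieties. This is still recorded as an expectation in [Ma].

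Borger and de Smit [BS2] obtained $K(X)=K^{\rm ab}$ for $\mathbb Q$ and for imaginary quadratic fields, and asked about other fields. Arithmetic Bost–Connes systems exist for every $K$ [Ya], but their construction takes class field theory as input.

The strongest related results I know are those of Ji, Song and Xie [JSX], which extend work of Dinh and Sibony [DS]. They treat *polarized* endomorphisms of normal *projective* varieties. If two such maps commute and have multiplicatively independent degrees, then over an algebraically closed field their iterates come from torus torsors over abelian varieties. They also show that abelian backward orbits of non-exceptional points force complex multiplication.

We assume neither properness nor a polarization, and the maps $\psi_\mathfrak q$ need not be finite. Canonical heights and Green currents are therefore unavailable. Theorem A also describes the scheme over $\mathbb Z$, together with all its Frobenius lifts. We make no claim about uniformization for $K\ne\mathbb Q$, or about forms of Hilbert's twelfth problem other than that of [BS2].

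### Method

The main step (§3) finds a $p$-adic residue disc that is a formal torus, on whose torsion the maps $\psi_\mathfrak a$ act exactly as Artin symbols. Over $\mathbb Q$ this yields multiplicative coordinates that are integral at almost all primes, and these turn out to be algebraic (§4). Over any $K$, transcendence theory then forces relations among the $\psi_\mathfrak a$ (§7).

## 2. Preliminaries

We write $\sigma_\mathfrak a$ for Artin symbols. A set $Z$ is *stable* under $\psi$ if $\psi(Z)\subset Z$.

**Lemma 2.1.** *Let $\mathfrak q\in P$, and let $\mathbb C_\mathfrak q$ be a completed algebraic closure of $K_\mathfrak q$. Each $\bar y\in X(\bar{\mathbb F}_\mathfrak q)$ has exactly one $\psi_\mathfrak q$-periodic lift $y\in X(O_{\mathbb C_\mathfrak q})$. It is defined over a finite unramified extension of $K_\mathfrak q$, and $\psi_\mathfrak qy=\operatorname{Frob}(y)$. It lies in every $\psi_\mathfrak q$-stable closed subscheme that contains $\bar y$ and is flat at $\mathfrak q$.*

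*Proof.* For lifts $a,b$ of $\bar y$, put $\delta(a,b)=\max|h(a)-h(b)|<1$, where $h$ runs over $\mathcal O_{X,\bar y}$. Let $\varpi$ be a uniformizer at $\mathfrak q$. The congruence $\psi_\mathfrak q^*h\equiv h^{N\mathfrak q}\pmod\varpi$ gives
$$\delta(\psi_\mathfrak qa,\psi_\mathfrak qb)\le\delta(a,b)\max(\delta(a,b),|\varpi|).$$
This proves uniqueness. By flatness there are lifts over some finite extension of $K_\mathfrak q$. A power of $\psi_\mathfrak q$ is a contraction on them, which proves existence. The Galois assertions follow from uniqueness. For the last assertion, apply existence to the subscheme. ∎

Call $y\in X(\bar K)$ **special** if $K(y)/K$ is abelian and $\psi_\mathfrak qy=\sigma_\mathfrak qy$ for almost all $\mathfrak q$. By Chebotarev's theorem, every conjugate of a special point $y$ equals $\psi_\mathfrak qy$ for infinitely many $\mathfrak q$.

**Lemma 2.2.** *(a) If $X$ is integral and its fibre at $\mathfrak q\in P$ is nonempty, then $\psi_\mathfrak q$ is dominant.*

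*(b) Let $Z\subset X_K$ be closed and stable under almost all $\psi_\mathfrak q$. Then almost all $\psi_\mathfrak q$ map each irreducible component of $Z$ dominantly to itself. The isolated points of $Z$ are special.*

*Proof.* (a) The map $\psi_\mathfrak q$ fixes a generic point $\eta$ of the fibre. The only generization of $\eta$ in characteristic zero is the generic point of $X$, so that point is fixed too.

(b) Apply the same argument in the closure of $Z$. For almost all $\mathfrak q$, the fibre of each component has a generic point lying on no other component.

An isolated point therefore has a Galois orbit that is permuted by almost all $\psi_\mathfrak q$. By Lemma 2.1, for almost all $\mathfrak q$, every Frobenius element above $\mathfrak q$ acts on this orbit as $\psi_\mathfrak q$. These maps commute, so Chebotarev's theorem shows that the Galois action is abelian. (This last argument is from [BS1].) ∎

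A $\Lambda$-periodic point lies in a finite stable set, so it is special.

Let $W=W(\bar{\mathbb F}_p)$, with Frobenius $\operatorname{Fr}$. The next lemma gives Katz's canonical coordinates [Ka].

**Lemma 2.3.** *Let $R=W[[t_1,\dots,t_d]]$ and $I=(t_1,\dots,t_d)$. Let $\Phi$ be a $\operatorname{Fr}$-semilinear lift of the Frobenius of $R/p$ that preserves $I$. Assume that $\Phi/p$ is bijective on $I/I^2$.*

*Then $I/I^2$ has a basis fixed by $\Phi/p$. Each fixed vector is the linear term of a unique $q\in W[1/p][[t]]$ with $q(0)=1$ and $\Phi q=q^p$. This $q$ lies in $R$.*

*Proof.* A bijective semilinear operator on a finite free $W$-module has a fixed basis. We may take it to consist of the classes of the $t_i$.

Suppose $q\in R$ solves the equation in degrees below $j$, where $j\ge2$. Then $\Phi q-q^p=pe$ with $e\in I^j$. Adding a form $h$ of degree $j$ solves the equation in degree $j$ exactly when $h-p^{j-1}h^{\operatorname{Fr}}$ equals the degree $j$ part of $e$. This has a unique solution over $W[1/p]$, and the solution is integral. ∎

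A fixed basis thus gives coordinates $q_1,\dots,q_d$ with $R=W[[q_1-1,\dots,q_d-1]]$. All solutions have the form $\prod q_i^{a_i}$ with $a_i\in\mathbb Z_p$. Hence any $W$-endomorphism of $(R,I)$ that commutes with $\Phi$ is an endomorphism of this formal torus. Its matrix of exponents is its derivative at the origin.

## 3. A reciprocity law in one residue disc

Let $X$ be an integral $\Lambda_P$-scheme, and put $d=\dim X_K$. Let $\mathfrak p\in P$ satisfy $K_\mathfrak p=\mathbb Q_p$, and suppose $X$ is smooth over $O$ at some point above $\mathfrak p$. Fix an embedding $\bar K\subset\mathbb C_p$ inducing $\mathfrak p$.

**Proposition 3.1.** *There are a special point $x\in X(W)$ in the smooth locus and an integer $f$ prime to $p$ with the following properties.*

*(a) We have $\psi_\mathfrak px=\sigma_\mathfrak px$, and $\Phi=\psi_\mathfrak p^*\otimes\operatorname{Fr}$ satisfies the hypotheses of Lemma 2.3 on the completion $R$ of $X_W$ along $x$. So the residue disc $D$ of $x$ is a formal torus. Each $\psi_\mathfrak a$ fixing $x$ acts on $D$ by a matrix $\rho(\mathfrak a)\in M_d(\mathbb Z_p)$, which is its derivative at $x$.*

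*(b) The points of $D_{\rm tors}\cong\mu_{p^\infty}^d$ are defined over the union of the ray class fields modulo $fp^s\infty$, $s\ge0$. Moreover*
$$\psi_\mathfrak ay=\sigma_\mathfrak ay\qquad\text{for all }y\in D_{\rm tors}\text{ and all }\mathfrak a\text{ prime to }fp.$$

The essential point in (b) is that a single $f$ works for all $y$, although $X$ need not be proper.

*Proof.* **Step 1: the choice of $x$.** In étale coordinates on the smooth locus, write $\psi_\mathfrak p^*t_i=t_i^p+pg_i$. Modulo $p$, the form $\bigwedge_i(t_i^{p-1}dt_i+dg_i)$ differs by an exact form from $\bigwedge_it_i^{p-1}dt_i$, which is not exact. So $d\psi_\mathfrak p/p$ is invertible on a nonempty open subset of the fibre.

The map $\psi_\mathfrak p$ is dominant, so it is finite over the complement of a proper closed subset of $X_K$. Let $J$ be the closure of that subset in $X$. Its fibres have dimension less than $d$.

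Choose a smooth point $\bar x\in X(\mathbb F_{p^r})$ outside $J$ at which $d\psi_\mathfrak p/p$ is invertible. Let $x$ be its periodic lift. It is the only fixed point of $\psi_\mathfrak p^r$ in $D$, so it is isolated in the fixed locus of $\psi_\mathfrak p^r$. That locus is stable under all $\psi_\mathfrak q$. Thus $x$ is algebraic and special, and (a) holds. Also $\rho(\mathfrak p^r)\in p^rGL_d(\mathbb Z_p)$.

**Step 2: the backward orbit.** Let $\mathbf x$ be the Galois orbit of $x$, and put
$$\mathcal B=\{y\in X(O_{\mathbb C_p}):\ \psi_\mathfrak p^ny\in\mathbf x\text{ for some }n\}.$$
The map $\psi_\mathfrak p^n$ is quasi-finite along the fibre at $\mathfrak p$, hence in a neighbourhood of it. So each $y\in\mathcal B$ is isolated in some $\psi_\mathfrak p^{-n}(\mathbf x)$, and is special.

The set $\mathcal B$ is stable under almost all $\psi_\mathfrak q$, hence under $\operatorname{Gal}(\bar K/K)$. Every point of $\mathcal B$ has a conjugate $y$ with $\psi_\mathfrak p^{rn}y=x$ for some $n$. Such a point reduces to $\bar x$, so it lies in $D_{\rm tors}$. Therefore $\mathcal B$ is the union of the conjugates of $D_{\rm tors}$. Since $D$ does not meet $J$, and $J$ is defined over $O$,
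$$\mathcal B\cap J(\bar K)=\emptyset.\tag{1}$$

Choose a multiple $N_0$ of $p$ such that each $\mathfrak q\nmid N_0$ lies in $P$ and $\psi_\mathfrak q$ acts as $\sigma_\mathfrak q$ on the finite set $D[p]$. A power of $\psi_\mathfrak q$ then fixes $x$ and is injective on $D[p]$, so its matrix lies in $GL_d(\mathbb Z_p)$. Consequently
$$\text{every point of $\mathcal B$ is $\psi_\mathfrak a$-periodic, for every $\mathfrak a$ prime to $N_0$.}\tag{2}$$

**Step 3: uniform integrality.** Put $J'=\bigcap\psi_\mathfrak a^{-1}(J)$, where $\mathfrak a$ runs over the ideals prime to $N_0$. Give it the reduced structure. It is a closed subscheme of $J$, stable under these $\psi_\mathfrak a$. Choose a multiple $N$ of $N_0$ such that, over $O[1/N]$:

- $\psi_\mathfrak p$ is finite over $X\setminus J$;
- $J'$ is flat;
- the points of $\mathbf x$ are integral.

Let $v$ be a place of $\bar K$ above some $\mathfrak q\nmid N$. We claim that all points of $\mathcal B$ are $v$-integral.

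Otherwise there is a nonintegral $y\in\mathcal B$ for which $y'=\psi_\mathfrak py$ is integral. Let $\mathfrak a$ be prime to $N_0$. By (2), $\psi_\mathfrak ay$ is nonintegral. Its image $\psi_\mathfrak ay'$ under $\psi_\mathfrak p$ is integral. By the valuative criterion, $\psi_\mathfrak ay'$ reduces into $J$.

This holds for every such $\mathfrak a$, so $y'$ reduces into $J'$. But $y'$ is $\psi_\mathfrak q$-periodic by (2). Lemma 2.1 gives $y'\in J'(\bar K)$, contradicting (1). This proves the claim.

**Step 4: conclusion.** By Step 3, (2) and Lemma 2.1, the abelian extension $K(\mathcal B)/K$ is unramified outside $N$, and $\psi_\mathfrak q=\sigma_\mathfrak q$ on $\mathcal B$ for all $\mathfrak q\nmid N$.

It follows that $\operatorname{Gal}(K(\mathcal B)/K(x))$ acts faithfully on $D_{\rm tors}$ through $GL_d(\mathbb Z_p)$. So it has an open pro-$p$ subgroup. By local class field theory, the inertia groups at primes not above $p$ are finite. A sufficiently high power of the prime-to-$p$ part of $N$ can therefore serve as $f$. ∎

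## 4. Construction of the torus

In §§4–6, $X$ is a normal integral $\Lambda$-scheme over $\mathbb Z$, with function field $F$ and relative dimension $d$.

We need a special case of the algebraicity criterion of the Chudnovskys and André [An]; see also [Bs]. We include its short proof.

**Lemma 4.1.** *Let $k\subset\mathbb C$ be a number field. Let $h\in k[[u_1,\dots,u_d]]$ be integral at almost all places and convergent near $0$ at every place. If $h(e^{z_1}-1,\dots,e^{z_d}-1)$ extends meromorphically to $\mathbb C^d$, then $h$ is algebraic over $k(u)$.*

*Proof.* Suppose not. For a large integer $E$, put $N=\lfloor(E^{d+1}/2)^{1/d}\rfloor$, so that $E=o(N)$.

Consider the monomials in $u_1,\dots,u_d,h$ with all exponents below $E$. Their coefficients of degree at most $j$ have a common denominator, and conjugates, of size $e^{O(j+E)}$. Siegel's lemma gives a nonzero $Q\in O_k[u,w]$, of degree below $E$ in each variable and with coefficients of size $e^{O(N)}$, such that $Q(u,h)$ has order $j\ge N$. By assumption $j$ is finite. A nonzero coefficient $c$ of degree $j$ satisfies $|c|\ge e^{-C_1j}$, by the product formula.

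Write $h(e^z-1)=a/b$ with $a,b$ entire and $b(0)=1$. The entire function $b^EQ(e^z-1,a/b)$ has $c$ as a Taylor coefficient of degree $j$. Cauchy's inequality on the polydisc of radius $R$ gives
$$|c|\le R^{-j}e^{C_2N+C(R)E}.$$
The constants $C_1,C_2$ do not depend on $R$ or $E$. Fix $R$ with $\log R>C_1+C_2$ and let $E\to\infty$. The two bounds contradict each other. ∎

**Proposition 4.2.** *Let $p$ be a prime with $X_{\mathbb F_p}\neq\emptyset$. There are an integer $f$ prime to $p$, a lattice $M$ of rank $d$, and a dominant morphism*
$$\pi:T=\operatorname{Spec}\mathbb Q(\zeta_f)[M]\longrightarrow X_{\mathbb Q}$$
*such that $\pi\circ[n]=\psi_n\circ\pi$ for all $n$ prime to $f$. One can choose $\pi$ so that it is invariant under no nontrivial translation of $T_{\bar{\mathbb Q}}$.*

*Proof.* **Step 1: generic smoothness.** The local ring at a generic point of $X_{\mathbb F_p}$ is a discrete valuation ring. Let $\mathfrak n$ be its maximal ideal. The operator $\delta h=(\psi_p^*h-h^p)/p$ satisfies
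$$\delta(ab)=a^p\delta b+b^p\delta a+p\,\delta a\,\delta b,$$
so it maps $\mathfrak n^2$ into $\mathfrak n$. Since $\delta p=1-p^{p-1}$ is a unit, $p$ is a uniformizer. The fibre is therefore generically smooth, and Proposition 3.1 applies.

Take $x$ and $f$ from that proposition, and put $k=\mathbb Q(\zeta_f)$. The field $\mathbb Q(x)$ lies in $\mathbb Q(\zeta_{fp^\infty})$ and is unramified at $p$, so it lies in $k$. We have $\psi_nx=\sigma_nx$ for all $n$ prime to $f$.

**Step 2: $\rho(n)=n$ whenever $n\equiv1\pmod f$.** Write $n=p^an'$ with $p\nmid n'$. Choose $g\in\operatorname{Gal}(\bar{\mathbb Q}_p/\mathbb Q_p)$ that acts as $\operatorname{Fr}^{-a}$ on $W$ and as the $n'$-th power on $\mu_{p^\infty}$. It acts as $\sigma_{n'}$ on $\mathbb Q(\zeta_{fp^\infty})$. So $gy=\psi_{n'}y$ for $y\in D_{\rm tors}$.

For $h\in R$ we have $h(\psi_p^agy)=g\big((\Phi^ah)(y)\big)$. Indeed, this holds on $W$ and on $\mathcal O_{X,\bar x}$, and extends by continuity. Taking $h=q_i$ gives
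$$q_i(\psi_ny)=g\big(q_i(y)^{p^a}\big)=q_i(y)^n.$$

**Step 3: global coordinates.** Let $\mathfrak m$ be the maximal ideal of the completed local ring of $X_k$ at $x$. For $n$ prime to $f$, the commuting operators $\Psi_n=\psi_n^*\otimes\sigma_n$ act on this ring. By Step 2, the operators $\Psi_n/n$ on $\mathfrak m/\mathfrak m^2$ depend only on $n\bmod f$. They form a semilinear action of $\operatorname{Gal}(k/\mathbb Q)$. By Hilbert's Theorem 90 there is an invariant basis.

Fix $n_0>1$ with $n_0\equiv1\pmod f$. The $k$-linear operator $\Psi_{n_0}$ acts as $n_0^j$ on $\mathfrak m^j/\mathfrak m^{j+1}$. So its $n_0$-eigenspace in $\mathfrak m$ maps isomorphically onto $\mathfrak m/\mathfrak m^2$. Lifting the invariant basis to this eigenspace gives formal coordinates $z_1,\dots,z_d$ with
$$\Psi_nz_i=nz_i\qquad\text{for all $n$ prime to $f$.}\tag{3}$$

Put $u_i=e^{z_i}-1$. Choose algebraic local parameters $t_i\equiv z_i\pmod{\mathfrak m^2}$. Let $h_1,\dots,h_s$ generate the ring of an affine neighbourhood of $x$ in $X_{\mathbb Q}$. We regard them as elements of $k[[u]]$.

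**Step 4: the $h_j$ satisfy the hypotheses of Lemma 4.1.** For almost all $\ell$, and every place of $k$ above $\ell$, the point $x$ extends to a section of the smooth locus. The completion along this section is $W(\bar{\mathbb F}_\ell)[[t]]$, and it contains the $h_j$. By (3), Lemma 2.3 applies to $\Psi_\ell$, and $e^{z_i}$ solves $\Psi_\ell q=q^\ell$. So the $u_i$ are integral coordinates, and the $h_j$ are integral as series in $u$.

Let $v$ be any finite place. Choose $n>1$ prime to $v$ with $n\equiv1\pmod f$. After rescaling $t$ and $z$ by the same constant, $\psi_n$ is given by $v$-integral series. Solve $z\circ\psi_n=nz$ degree by degree. The degree $j$ part of $z$ becomes integral after multiplication by $\prod_{i=2}^j(n^i-n)$. This product has valuation $O(j)$, because $v(n^i-1)\le v(i)+O(1)$. Hence $z(t)$, its inverse, and the $h_j$ converge near $0$.

At an archimedean place, convergence is Poincaré's linearization theorem for the multiplier $n_0\cdot\mathrm{Id}$. The equation $\varphi(n_0z)=\psi_{n_0}\varphi(z)$ extends the inverse of $z$ to a holomorphic map $\varphi:\mathbb C^d\to X(\mathbb C)$. Its image lies in no proper closed subset of $X_{\mathbb Q}$. So the functions $h_j\circ\varphi$ are meromorphic on $\mathbb C^d$.

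**Step 5: algebraization.** By Lemma 4.1, each $h_j\circ\varphi$ is algebraic over $\mathbb C(e^{z_1},\dots,e^{z_d})$. Its translates by $2\pi i\mathbb Z^d$ satisfy the same equation, so there are only finitely many of them. Hence $\varphi$ is periodic under $2\pi ic\,\mathbb Z^d$ for some integer $c\ge1$.

Let $M$ be the lattice generated by the $e^{z_i/c}$. Then $\varphi$ descends to a holomorphic map $\pi$ on the corresponding complex torus. The $h_j\circ\pi$ are meromorphic and algebraic, hence rational. They are defined over $k$, because their Taylor series at the identity are. A rational function that is holomorphic at a smooth point is regular there, so $\pi$ is a morphism. Equation (3) gives the equivariance.

Finally, $\pi$ is generically finite, so the translations preserving it form a finite subgroup. Dividing by this subgroup replaces $M$ by a sublattice. ∎

## 5. Uniqueness and the Galois property

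Let $n>1$. An **$n$-chart** is a generically finite morphism $\pi:T\to X_{\bar{\mathbb Q}}$ from a $d$-dimensional torus, such that $\pi(t^n)=\psi_n\pi(t)$ and no nontrivial translation preserves $\pi$. Proposition 4.2 gives an $n$-chart for each embedding of $\mathbb Q(\zeta_f)$ and each $n>1$ with $n\equiv1\pmod f$.

We use the standard fact that an irreducible closed subvariety $Z$ of a torus with $[n]Z=Z$ is a torsion translate of a subtorus [Hi, Lemme 10]. It follows that a nonempty closed $[n]$-stable set $Z$ contains such a translate of dimension $\dim Z$ that is periodic under $[n]$. Indeed, the chain $[n^j]Z$ stabilizes, and $[n]$ permutes the components of its limit.

**Lemma 5.1.** *Every $n$-chart is quasi-finite.*

*Proof.* Suppose not. The locus where $\pi$ is not quasi-finite is closed and $[n]$-stable, so it contains a periodic point. The fibre through that point has positive dimension and is stable under a power of $[n]$. Replace $n$ by a suitable power. We obtain a coset $C$ of a nontrivial subtorus $S$ such that $[n]C=C$ and $\pi(C)$ is a single point $y$.

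Let $I$ be the ideal of $C$. The image of $\mathcal O_{X_{\bar{\mathbb Q}},y}$ in $\mathcal O(T)/I^j$ is finite-dimensional and stable under $[n]^*$. The operator $[n]^*$ is injective on $\mathcal O(T)/I^j$, since $[n]$ is étale and maps $C$ onto itself. It multiplies $S$-weights by $n$. So a finite-dimensional stable subspace involves only the weight zero.

This holds for every $j$. Hence $\operatorname{Lie}S$ kills $\pi^*\mathcal O_{X_{\bar{\mathbb Q}},y}$, which contradicts generic finiteness. ∎

**Lemma 5.2.** *Let $\pi:T\to X_{\bar{\mathbb Q}}$ and $\pi':T'\to X_{\bar{\mathbb Q}}$ be $n$-charts. Each irreducible component of their fibre product that dominates $T$ is the graph of a map $t\mapsto b\,\beta(t)$, where $\beta:T\to T'$ is an isomorphism of groups and $b^{n-1}=1$.*

*Proof.* These components have dimension $d$ and dominate $T'$. The map $[n]$ sends each of them onto one of them. Some forward image of a given component $C$ is therefore periodic, hence a coset of a subtorus $S$. Then $C$, being a component of its preimage, is also a coset of $S$.

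The kernel of $S\to T$ consists of translations preserving $\pi'$, so it is trivial. The same holds for $S\to T'$. Thus $C$ is the graph of some $b\beta$, and $\pi(t)=\pi'(b\beta(t))$.

Applying $\psi_n$ gives $\pi(t^n)=\pi'(b^n\beta(t^n))$. So translation by $b^{n-1}$ preserves $\pi'$, and $b^{n-1}=1$. ∎

A **monomial group** is a finitely generated subgroup $A\subset\bar F^\times$ of rank $d$ that is stable under $\operatorname{Gal}(\bar F/F)$ and satisfies $F\subset\mathbb Q(A)$. We can write $A=\mu_m\times M$, and then $\mathbb Q(A)$ is the fraction field of $\mathbb Z[\zeta_m][M]$. Call $A$ **good at $\ell$** if $\ell\nmid m$ and $[\ell]$ restricts to $\psi_\ell^*$ on $F$.

**Proposition 5.3.** *There is a monomial group $A=\mu_m\times M$ that is good at every prime with nonempty fibre, and for which $\operatorname{Spec}\mathbb Q(\zeta_m)[M]\to X_{\mathbb Q}$ is a quasi-finite morphism.*

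*Proof.* Fix a prime $p$ with nonempty fibre, and take $f$ and $M$ from Proposition 4.2. Choose $n\equiv1\pmod f$ with $p\mid n$.

An $F$-embedding $\iota:\mathbb Q(\zeta_f)(M)\to\bar F$ determines an $n$-chart, together with a generic $\bar F$-point of its torus above the tautological point of $X(\bar F)$. By Lemma 5.2, the group $A_p=\mu_{n-1}\,\iota(M)$ does not depend on $\iota$. So $A_p$ is a monomial group. It is good at all primes not dividing $n-1$, and these include $p$. Lemma 5.2, applied to the charts from two different primes, also shows that $A_p\mu_\infty$ does not depend on $p$.

We now improve a monomial group one prime at a time. Let $A$ be a monomial group with $A\mu_\infty=A_p\mu_\infty$. Let $\mu^{(p)}$ be the group of roots of unity of order prime to $p$, and put
$$A'=A\mu_{p^\infty}\cap A_p\mu^{(p)}.$$
This group is Galois stable, and its torsion subgroup is the prime-to-$p$ torsion of $A$. Since $\mu_\infty=\mu_{p^\infty}\times\mu^{(p)}$, we have
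$$A'\mu_{p^\infty}=A\mu_{p^\infty},\qquad A'\mu^{(p)}=A_p\mu^{(p)}.\tag{4}$$
Hence $F\subset\mathbb Q(A'\mu_{p^\infty})\cap\mathbb Q(A'\mu^{(p)})=\mathbb Q(A')$. So $A'$ is a monomial group.

Whether a monomial group $A$ is good at $\ell$ depends only on $A\mu^{(\ell)}$. By (4), $A'$ is good at $p$ and at every $\ell\ne p$ at which $A$ is good. Starting from one of the groups $A_p$, finitely many such steps give the required group.

These steps do not change $A\mu_\infty$, so they do not change the torus as a variety over $\bar{\mathbb Q}$. The last assertion therefore follows from Proposition 4.2 and Lemma 5.1. ∎

## 6. Proof of Theorem A

Take $A=\mu_m\times M$ from Proposition 5.3. Put $k=\mathbb Q(\zeta_m)$ and $T=\operatorname{Spec}k[M]$. The extension $\mathbb Q(A)/F$ is finite and Galois, and its group $\Gamma$ acts faithfully on $A$.

Let $Y$ be the normalization of $X$ in $\mathbb Q(A)$. Then $X=Y/\Gamma$. For each prime $p$ with nonempty fibre, $[p]$ extends to $Y$ and covers $\psi_p$. By Zariski's main theorem, $T$ is open in $Y_{\mathbb Q}$. It remains to show that $Y$ is open in a toric scheme.

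**Step 1: the prime divisors in $Y_{\mathbb Q}\setminus T$ are toric.** For almost all $\ell$, the fibre $Y_{\mathbb F_\ell}$ is reduced and contains the reduction of $T$ as a dense open subset. So $[\ell]$ is a Frobenius lift on $Y$. Since $[\ell]$ is finite on $T$ and $Y$ is separated, $[\ell]^{-1}(T)=T$. The boundary $Y_{\mathbb Q}\setminus T$ is therefore stable.

Let $v$ be the valuation of a boundary divisor. By Lemma 2.2, for a large prime $\ell\equiv1\pmod m$, the valuation $v\circ[\ell]$ is proportional to $v$. Since $v$ has no centre on $T$, it is nonzero on $M$. Hence $v\circ[\ell]=\ell v$.

Choose a basis $q_1,\dots,q_d$ of $M$ with $v(q_1)>0$ and $v(q_i)=0$ for $i>1$. Let $\mathfrak n$ be the centre of $v$ on $C=k[q_2^{\pm1},\dots,q_d^{\pm1}]$. The map $[\ell]$ is étale and fixes the point $\mathfrak n$, so the image of $\mathfrak n$ generates $\mathfrak nC_\mathfrak n$. If $\mathfrak n\ne0$, the positive number $\min_{h\in\mathfrak n}v(h)$ would equal $\ell$ times itself. So $\mathfrak n=0$, and $v$ is the $q_1$-adic valuation.

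**Step 2: the vertical prime divisors of $Y$ are Gauss valuations.** This means that they are defined by minimal primes over some $p$ in $\mathbb Z[\zeta_m][M]$.

Let $v$ be the valuation of a prime divisor above $p$, normalized by $v(p)=1$. Its restriction to $F$ is fixed by $\psi_p$. The extensions of this restriction form one $\Gamma$-orbit, which is stable under composition with $[p]$. Since $\Gamma$ permutes the Gauss valuations, we may assume that $v\circ[n]=v$ for some power $n>1$ of $p$ with $n\equiv1\pmod m$. Then $v$ vanishes on $M$.

Let $\kappa$ be the residue field of the centre of $v$ on $\mathbb Z[\zeta_m][M]$. A complete algebraically closed valued extension of $(k(M),v)$ contains a copy of $W(\kappa^{\rm perf})$, compatibly with residue fields. In that extension, write each basis element $q_i$ of $M$ as $\tau_iw_i$, where $\tau_i$ is a Teichmüller element and $v(w_i-1)>0$. For $h\in\mathbb Z[\zeta_m][M]$ and every $j$,
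$$v(h)=v\big(h(\tau^{n^j}w^{n^j})\big),\qquad v\big(h(\tau^{n^j})\big)=v(h(\tau)).$$
The second equality holds because the Witt vector Frobenius is an isometry. Since $w^{n^j}\to1$, we obtain $v(h)=v(h(\tau))$.

So the residue field of $v$ embeds in $\kappa^{\rm perf}$. That residue field has transcendence degree $d$, hence so does $\kappa$. The centre of $v$ is thus a minimal prime over $p$, as claimed.

**Step 3: local toric models.** We adapt an argument of Sumihiro. Let $B$ be the localization of $\mathbb Z[\zeta_m]$ at a maximal ideal in the image of $Y$. By Steps 1 and 2, the prime divisors of $Y_B$, viewed as valuations, are those of $T_B=\operatorname{Spec}B[M]$ together with finitely many toric valuations $v_i$.

Let $V\subset Y_B$ be a nonempty affine open subset. Its complement has pure codimension one; call this reduced divisor $E$. Since $B[M]$ is factorial, there is $g\in B[M]$ whose order along each prime divisor of $T_B$ equals the multiplicity of that divisor in $E$. Put $e_i=\operatorname{mult}_{v_i}(E)-v_i(g)$ and
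$$R_j=\{h\in B[M]:v_i(h)\ge-je_i\text{ for all }i\}.$$
Then $H^0(Y_B,\mathcal O(jE))=g^{-j}R_j$. The ring $\bigoplus_{j\ge0}R_j$ is the $B$-algebra of the lattice points in a rational polyhedral cone. So $Y'=\operatorname{Proj}\bigoplus R_j$ is a toric $B$-scheme, and $V$ is its open subset $D_+(g)$. The torus of $Y'$ is $T_B$, since its function field is $k(M)$.

**Step 4: the torus acts.** Let $\Omega\supset V$ be the domain of definition of the birational map $\jmath:Y'\dashrightarrow Y_B$. Take a large prime $\ell\equiv1\pmod m$.

If $y\in\Omega$, then $\jmath\circ[\ell]=[\ell]\circ\jmath$ is defined at $y$. The map $[\ell]$ is finite and surjective on the normal scheme $Y'$. By going-down, a rational function whose pullback is regular at $y$ is regular at $[\ell]y$. Hence $[\ell]\Omega\subset\Omega$.

The closed complement $Z=Y'\setminus\Omega$ thus satisfies $[\ell]^{-1}Z\subset Z$. The chain of iterated preimages stabilizes, and $[\ell]$ is surjective, so $[\ell]^{-1}Z=Z$. In each geometric fibre, $Z$ is then invariant under the $\ell$-power torsion of the torus, which is Zariski dense. So $\Omega$ is $T_B$-stable.

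The morphisms $T_B\times V\to\Omega\to Y_B$ now glue, as $V$ varies, to an action of $T_B$ on $Y_B$. The map $\jmath$ is equivariant and is an open immersion on $V$. It is therefore étale and birational on $T_B\cdot V$, hence an open immersion there.

Thus $Y_B$ is covered by torus-stable open subsets of toric $B$-schemes. In particular $Y_{\mathbb Q}$ is a toric variety, with some fan $\Delta$, and every local ring of $Y$ is a local ring of $Y_\Delta$. Both schemes are separated and of finite type, so $Y$ is open in $Y_\Delta$. ∎

**Proof of the Corollary.** A nonzero $\lambda$-ring contains $\mathbb Z$, so Theorem A applies, with $m=1$ and $Y$ affine. The ring of $Y$ is the intersection of the valuation rings of its prime divisors. By Steps 1 and 2 it is $\mathbb Z[S]$, where $S=\{s\in M:v_i(s)\ge0\text{ for all }i\}$.

Conversely, $\mathbb Z[S]^\Gamma$ is a finitely generated normal domain in which no prime is invertible. It is stable under $h\mapsto([p]h-h^p)/p$, so it is a $\lambda$-ring. ∎

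**Arbitrary $\Lambda$-schemes.** By Lemma 2.2, almost all $\psi_p$ preserve each irreducible component and lift to its normalization. For almost all $p$, the fibre of the normalization is reduced, and the normalization map is an isomorphism on a dense open subset of that fibre. So the lift of $\psi_p$ is a Frobenius lift. Invert the remaining primes and put $\psi_p=\mathrm{id}$ for them. Theorem A then applies.

**Example.** The involution $x\leftrightarrow y$ of the toric ring $\mathbb Z[x,y,z]/(xy-z^r)$ has ring of invariants $\mathbb Z[x+y,z]$. This gives a $\Lambda$-structure on $\mathbb A^2$ for each $r\ge1$. By Lemma 5.2, the $\Lambda$-structure determines the surface $xy=z^r$ over $\bar{\mathbb Q}$, and hence determines $r$. So $\mathbb A^2$ has infinitely many non-isomorphic $\Lambda$-structures, which answers a question in [Bo, §2.5].

## 7. Proof of Theorem B

Put $n=[K:\mathbb Q]$. Let $\tau$ run over the embeddings $K\to\bar{\mathbb Q}_p$, and let $\log$ be the $p$-adic logarithm. We use two published theorems.

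**Waldschmidt–Masser** ([Wa]; see [Da] for a proof in the $p$-adic case). *Let $\mathsf M$ be an $a\times b$ matrix of logarithms of algebraic $p$-adic units, of rank less than $ab/(a+b)$. Then there are subspaces $V\subset\mathbb Q^a$ and $V'\subset\mathbb Q^b$ with $V^{t}\,\mathsf M\,V'=0$ and $\dim V/a+\dim V'/b>1$.*

**Weak approximation** (Voskresenskiĭ; see [Sa]). *For a torus $H$ over $\mathbb Q$, the closure of $H(\mathbb Q)$ in $\prod_{v\le\infty}H(\mathbb Q_v)$, with the product topology, is open.*

The use of transcendence below follows the approach of Serre and Henniart to abelian $\ell$-adic representations [Se, He].

**Lemma 7.1.** *Let $\alpha_1,\alpha_2,\ldots\in O$ be prime to $p$, and suppose that the numbers $\tau(\alpha_j)$ are multiplicatively independent. Let $\lambda(\gamma)=\sum_\tau c_\tau\log\tau(\gamma)$ with $c_\tau\in\mathbb C_p$.*

*(a) If $\lambda$ vanishes on a subgroup of $\langle\alpha_1,\alpha_2,\dots\rangle$ of rank greater than $n(n-1)$, then all $c_\tau$ are zero.*

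*(b) If every $\lambda(\alpha_j)$ is the logarithm of an algebraic $p$-adic unit, then all $c_\tau$ are rational.*

*Proof.* (a) Take independent elements $\gamma_1,\dots,\gamma_b$ of the subgroup, with $b>n(n-1)$. The entries of the matrix $(\log\tau\gamma_j)$ are linearly independent over $\mathbb Q$, so subspaces $V,V'$ as above cannot exist. The rank is therefore at least $nb/(n+b)>n-1$.

(b) Take $b=2n(n+1)$, and adjoin the row $(\lambda(\alpha_j))_{j\le b}$ to the matrix $(\log\tau\alpha_j)_{j\le b}$. The rank is at most $n<(n+1)b/(n+1+b)$. So subspaces $V,V'$ exist, and both are nonzero.

By independence, no nonzero vector of $V$ has last coordinate zero. So $\dim V=1$ and $\dim V'>2n^2$. Hence $\lambda$ agrees with a rational combination of the $\log\tau$ on a subgroup of rank greater than $2n^2$. Apply (a) to the difference. ∎

**Proposition 7.2.** *For every $\Lambda_P$-scheme $X$ there is an integer $f_0$ with the following property. If $\alpha,\beta\in O$ are totally positive, $\alpha\equiv\beta\equiv1\pmod{f_0}$, and $\alpha/\beta\in H(\mathbb Q)$, then $\psi_{(\alpha)}=\psi_{(\beta)}$ on $X(\bar K)$.*

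*Proof.* By Lemma 2.2 we may shrink $P$ and assume that $X$ is integral. Apply Proposition 3.1 at a large prime $\mathfrak p$ of degree one. Put $f_0=fp^s$ with $s$ large. Let $\mathcal S$ be the monoid of totally positive $\alpha\in O$ with $\alpha\equiv1\pmod{f_0}$.

For $\alpha\in\mathcal S$, the map $\psi_{(\alpha)}$ fixes $x$, and $\rho(\alpha)$ is the matrix of $\sigma_{(\alpha)}$ on $D_{\rm tors}$. By Artin reciprocity, $\rho$ extends to a continuous homomorphism on $1+p^s(O\otimes\mathbb Z_p)$. For $s$ large its values are congruent to $1$ modulo $p^2$. Therefore
$$\log\rho(\alpha)=\sum_\tau C_\tau\log\tau(\alpha)$$
with commuting matrices $C_\tau$. Since $\rho(\alpha)$ is the derivative of $\psi_{(\alpha)}$ at $x$, we can change basis so that all $\rho(\alpha)$ lie in $M_d(K(x))$.

Choose $\alpha_1,\alpha_2,\ldots\in\mathcal S$ successively as follows. Take a prime $\ell_j$ that splits completely in $K$ and is prime to $f_0$ and to the earlier $\alpha_i$. Require $\alpha_j$ to be divisible by exactly one prime above $\ell_j$. The numbers $\tau(\alpha_j)$ are then multiplicatively independent.

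Let $N_\tau$ be the nilpotent part of $C_\tau$. The matrix $\sum_\tau N_\tau\log\tau(\alpha)$ is the logarithm of the unipotent part of $\rho(\alpha)$. It lies in the finite-dimensional $\mathbb Q$-vector space $M_d(K(x))$. So it vanishes on a subgroup of $\langle\alpha_1,\alpha_2,\dots\rangle$ of infinite rank, and Lemma 7.1(a) gives $N_\tau=0$. The $C_\tau$ are thus simultaneously diagonalizable.

Let $(c_\tau)$ be a joint eigenvalue. The eigenvalues of $\rho(\alpha)$ are algebraic, so $c_\tau\in\mathbb Q$ by Lemma 7.1(b). Choose a common denominator $e$, and consider the character $\chi=\prod\tau^{ec_\tau}$ of $\operatorname{Res}_{K/\mathbb Q}\mathbb G_m$.

A unit $\varepsilon\in\mathcal S$ generates the unit ideal, so $\rho(\varepsilon)=1$ and $\log\chi(\varepsilon)=0$. It follows that $\chi(O^\times)$ is finite. Hence $\chi$ is trivial on $H$.

If $\alpha/\beta\in H(\mathbb Q)$, we conclude that $\rho(\alpha)=\rho(\beta)$. Then $\psi_{(\alpha)}$ and $\psi_{(\beta)}$ agree on $D$, and hence on the integral separated scheme $X$. ∎

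**Proof of (1).** Let $U$ be the group of $u\in H(\hat{\mathbb Z})$ such that $u\equiv1\pmod{f_0}$ and $(u,1_\infty)$ lies in the closure of $H(\mathbb Q)$. By weak approximation, $U$ is open, hence of finite index. We show that $\operatorname{rec}(U)$ fixes every special point $y$.

Choose a multiple $c$ of $f_0$ such that $y$ is defined over the ray class field modulo $c\infty$, and $\psi_\mathfrak ay=\sigma_\mathfrak ay$ for all $\mathfrak a$ prime to $c$. Given $u\in U$, choose a totally positive $\gamma\in H(\mathbb Q)$ with $\gamma\equiv u\pmod c$. Write $\gamma=\alpha/\beta$, where $\alpha\in O$ and $\beta$ is a positive integer congruent to $1$ modulo $c$. By Proposition 7.2,
$$\operatorname{rec}(u)^{-1}y=\sigma_{(\alpha)}y=\psi_{(\alpha)}y=\psi_{(\beta)}y=\sigma_{(\beta)}y=y.\qquad∎$$

**Proof of (3).** Here $O^\times$ is infinite, so $\dim H\ge1$. For almost all $\ell$ that split completely in $K$, the group $U$ contains $H(\mathbb Z_\ell)\cong(\mathbb Z_\ell^\times)^{\dim H}$. So $U$ has infinitely many elements of order $2$, and is not topologically finitely generated.

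Closed subgroups of topologically finitely generated abelian profinite groups are again topologically finitely generated. The kernel of $\operatorname{rec}$ on $U$ lies in the closure of $O^\times$, so it is topologically finitely generated. Hence $\operatorname{rec}(U)$ is not, and neither is the larger group $\operatorname{Gal}(K^{\rm ab}/K(X))$. ∎

A positive answer to (Q1), (Q2) or (Q3) of [BS2] would make $K(X)$ contain all ray class fields whose modulus is prescribed outside $P$. The Galois group of $K^{\rm ab}$ over their union is topologically finitely generated, so (3) excludes this.

**Proof of (2).** By the theorem of Artin and Weil [Se, Ch. II], the characters trivial on $H$ are generated by the norm and the type norms $\prod_{\tau\in\Theta}\tau$. Here $\Theta$ runs over the types induced from CM types of CM subfields of $K$. By Casselman's theorem [Sh, Theorem 6], each type norm is the infinity type of the Hecke character of an abelian variety over $K$ with complex multiplication over $K$ by a maximal order.

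Let $G$ be the product of $\mathbb G_m$ and these abelian varieties. For suitable $N$, the norm and the Hecke characters give commuting Frobenius lifts on $G$ over $O[1/N]$. An open subgroup of $\hat O^\times$ acts on $G_{\rm tors}$ through the inverses of the norm and the type norms. So $\operatorname{Gal}(K^{\rm ab}/K(G_{\rm tors}))$ is commensurable with $\operatorname{rec}H(\hat{\mathbb Z})$. It follows that $L\subset L_0K(G_{\rm tors})$ for some finite abelian extension $L_0/K$.

Enlarge $N$ so that it is divisible by the conductors of $L_0$ and of the Hecke characters. Put $X=G\sqcup\operatorname{Spec}O_{L_0}[1/N]$, with the Artin symbols acting on the second part. For $\mathfrak q\mid N$, let $\psi_\mathfrak q$ be the projection onto the identity section of $G$. This makes $X$ a $\Lambda$-scheme.

Integral idèles that are congruent modulo $e$ have norms and type norms congruent modulo $e$. So the points of $G[e]$ are $\Lambda$-periodic for the cycle $eN\infty$. The same holds for the points of the second part. Hence $L\subset K(X)$. ∎
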